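# On V-filtration, Hodge filtration and the regularity of polarizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a fiber of a smooth morphism $X\to\mathbf A^r$, and let $\mathcal M$ be a polarized Hodge module on $X$. We show that the Hodge filtration and the $V$-filtration along $Z$ determine the Hölder regularity of the fiber integrals of the polarization. No normal crossing hypothesis is needed. As an application, a flat morphism of smooth complex varieties has $k$-rational fibers if and only if it sends smooth compactly supported measures to measures with $C^{2k}$ density. We give a similar criterion for $k$-Du Bois fibers, and a regularity theorem for Hodge–Riemann forms in degenerating families.

## 1. Introduction

### 1.1. Motivation

On a curve, the $V$-filtration of a polarized Hodge module records the growth of the polarization [Sch]. In higher dimension, the norm estimates of [CKS] and [Kas] assume that the singularities form a normal crossing divisor. One can arrange this by blowing up, but Hölder regularity is not invariant under blow-ups.

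Chen and Dirks [CD] proved that the Hodge filtration is compatible with the $V$-filtration along a smooth subvariety of any codimension. Their theorem led to the minimal exponent of a local complete intersection, which detects higher Du Bois and higher rational singularities [CDMO], [CDM]. We give these filtrations an analytic meaning.

The difficulty is uniformity. The $V$-filtration describes dilations centered at one point of $\mathbf A^r$, while a Hölder estimate concerns all nearby centers and all scales. We show that the Hodge filtration supplies the missing information.

### 1.2. Main Results

Let $t=(t_1,\dots,t_r):X\to\mathbf A^r$ be a smooth morphism from a complex affine variety, and put $Z=t^{-1}(0)$. Let $(\mathcal M,F)$ be a Hodge module on $X$ with strict support not contained in $Z$. We view its polarization as a Hermitian pairing $S$ with values in distributions on $X$. For sections $m,m'$ and a smooth compactly supported density $\chi$ on $X$, put
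$$u_{m,m',\chi}=t_*\big(S(m,\overline{m'})\,\chi\big).$$
This is a distribution on $\mathbf C^r$. For $x\in Z$, define
$$\alpha_x(\mathcal M)=\min\{\,p+\lambda \;:\; p\in\mathbf Z,\ 0\le\lambda<1,\ (F_p\mathrm{gr}_V^\lambda\mathcal M)_x\ne0\,\}\in\mathbf Q\cup\{\infty\}.$$
Let $\mathcal C^s$, $s\in\mathbf R$, be the local Hölder–Zygmund spaces. For positive nonintegral $s$ they are the usual Hölder spaces.

**Theorem A.** *Let $\alpha=\alpha_x(\mathcal M)$.*

(a) *If $p<\alpha$ and $s<2(\alpha-p-r)$, then $x$ has a Euclidean neighborhood $\Omega$ such that $u_{m,m',\chi}\in\mathcal C^s$ for all $m,m'\in F_p\mathcal M$ and all $\chi$ supported in $\Omega$.*

(b) *If $\alpha<\infty$, $p=\lceil\alpha\rceil-1$ and $s>2(\alpha-p-r)$, then no such neighborhood exists.*

When $Z$ is a point, the theorem concerns the polarization itself. It then applies to variations of Hodge structure on the complement of an arbitrary divisor, whether or not they come from geometry. By a closed embedding, it also applies to morphisms from singular varieties.

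For a local complete intersection $Z$, write $\widetilde\alpha_x(Z)$ for the minimal exponent of [CDMO].

**Theorem B.** *Let $f:X\to Y$ be a flat morphism of smooth complex varieties, with $r=\dim Y\ge1$. Let $x\in X$, and let $Z$ be the fiber through $x$. Then*
$$2(\widetilde\alpha_x(Z)-r)=\sup\{\,s: f_*\chi\in\mathcal C^s\text{ for all }\chi\text{ supported sufficiently near }x\,\}.$$
*Moreover, for every integer $k\geq 0$:*

(a) *All fibers of $f$ are $k$-rational if and only if $f_*\chi$ is $2k$ times continuously differentiable for every $\chi$.*

(b) *All fibers of $f$ are $k$-Du Bois if and only if $f_*\chi\in\mathcal C^s$ for every $\chi$ and every $s<2k$.*

**Corollary C.** *Suppose in addition that $f$ is projective, with $k$-rational fibers of dimension $n$. For $0\le p\le k$, consider the Hodge bundle $F^{n-p}R^if_*\mathbf C$ over the locus of smooth fibers, and its extension to $Y$ given by the Hodge filtration of the intersection complex. The polarization, evaluated on two sections of this extension, extends to a function of class $C^{2(k-p)}$.*

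The model for Theorem B is the theorem of Aizenbud and Avni [AA]. Over nonarchimedean fields, it characterizes flat morphisms whose fibers have rational singularities by continuity of the densities. Archimedean versions and $L^q$ estimates appear in [Rei] and [GHS]. These results concern $k=0$.

For $r=1$, the densities have asymptotic expansions [Bar], and Davis, Lőrincz and Yang [DLY] related the first singular term to the minimal exponent. Uniform estimates in families for integrals without cancellation go back to [DK]. To our knowledge, Theorem A is new for $r\ge2$, as are the criteria of Theorem B for $r\ge2$ and $k\ge1$. We do not determine the logarithmic factors at the critical exponent, and we do not treat other local fields.

### 1.3. Strategy of the proof

It suffices to bound the convolution of $u$ with the Riesz kernel $|t|^{-2a}$. This kernel is an average of the kernels $|\xi\cdot t|^{-2a}$. We therefore twist $\mathcal M$ by a power of $g=\xi\cdot(t-y)$, a translate of the function used in [CD] to construct the Fourier transform.

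The bound on $\alpha$ says that, at $y=0$, one step of the Hodge filtration of the twisted module equals the corresponding step of the pole order filtration. Nakayama's lemma propagates this along every arc of centers and scales. We then show that if a uniform estimate failed, it would fail along one such arc. Sharpness comes from the polarization of nearby cycles.

### 1.4. Outline

Section 2 fixes conventions. Section 3 compares the $V$-filtrations along $Z$ and along $\xi\cdot t$. Section 4 studies the twisted modules in families. Section 5 passes from arcs to uniform estimates. Theorem A is proved in Section 6, and the applications in Section 7.

## 2. Preliminaries

### 2.1. Convention and Notation

We use algebraic left $\mathcal D$-modules. A (mixed) Hodge module means a direct summand of the complexification of one in the sense of [Sai88], [Sai90]. Thus all $V$-filtrations have rational jumps. Smooth pullback does not shift $F$. Shifting $F$ changes $\alpha$ and $p$ equally, so it does not affect Theorem A.

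After shrinking $X$, we complete $t$ to a system of étale coordinates. Put $\partial_i=\partial_{t_i}$ and $\theta=\sum t_i\partial_i$.

For $s<0$, a distribution $u$ on $\mathbf C^r$ lies in $\mathcal C^s$ if, for some $Q$,
$$\big|\big\langle u,\ \varepsilon^{-2r}\psi\big((\cdot-y)/\varepsilon\big)\big\rangle\big|\le C\varepsilon^s\|\psi\|_{C^Q}$$
for all small $\varepsilon$ and all $\psi$ supported in the unit ball, locally uniformly in $y$. We use local elliptic regularity in the scale $\mathcal C^s$ [Tay, Ch. 13].

### 2.2. $V$-filtrations

Our indexing is that of [CD]: the operator $\theta+r-\lambda$ is nilpotent on $\mathrm{gr}_V^\lambda$. A mixed Hodge module $\mathcal M$ has the following properties.

**(V1)** A section $m$ lies in $V^\lambda$ if and only if, locally, $b(\theta+r)m\in V^1\mathcal D\cdot m$ for a nonzero polynomial $b$ whose roots are $\ge\lambda$.

**(V2)** For $\lambda\ne r$, the map $(\partial_i):\mathrm{gr}_V^\lambda\to(\mathrm{gr}_V^{\lambda-1})^r$ is injective, because $\theta$ is invertible on $\mathrm{gr}_V^\lambda$.

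**(V3)** For $\lambda<0$, one has $F_p\mathrm{gr}_V^\lambda=\sum_i\partial_iF_{p-1}\mathrm{gr}_V^{\lambda+1}$ [CD, Theorem 1.1]. In particular, $F_{p_0-1}\mathcal M=0$ implies $F_\ell\mathcal M\subseteq V^{p_0-\ell}\mathcal M$.

For a smooth hypersurface $i:\{g=0\}\hookrightarrow X$ with complement $j$, we also use the following facts from [Sai88, §3.2] and [Sai90, 2.24].

**(V4)** For $\lambda>0$, one has $V^\lambda\mathcal M=V^\lambda\mathcal M(*g)$ and $F_pV^\lambda\mathcal M=V^\lambda\mathcal M\cap j_*j^*F_p\mathcal M$. Moreover,
$$F_p\mathcal M(*g)=\sum_{k\ge0}\partial_g^k\big(V^0\mathcal M(*g)\cap j_*j^*F_{p-k}\mathcal M\big).$$

**(V5)** Up to a fixed shift, the Hodge filtration on $\mathcal H^1i^!\mathcal M=\mathcal M/g\mathcal M$ is the image of $F_\bullet V^1\mathcal M$.

**Lemma 2.1.** *For $\ell\in\mathbf Z$ and $\beta\in(0,1]$, one has $\alpha_x(\mathcal M)\ge\ell+\beta$ if and only if $F_\ell\mathcal M\subseteq V^\beta\mathcal M$ at $x$.*

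*Proof.* Suppose $\alpha_x\ge\ell+\beta$, and let $\lambda<\beta$. Choose $j\ge0$ with $\lambda+j\in[0,1)$. By (V3), $F_\ell\mathrm{gr}_V^\lambda$ is obtained by differentiating $F_{\ell-j}\mathrm{gr}_V^{\lambda+j}$, which is zero.

Conversely, suppose $F_p\mathrm{gr}_V^\lambda\neq0$ with $\lambda\in[0,1)$ and $p+\lambda<\ell+\beta$. Then $p\le\ell$, and (V2) gives $F_\ell\mathrm{gr}_V^{\lambda+p-\ell}\ne0$. This index is less than $\beta$. ∎

### 2.3. Polarizations

We use polarizations in the Hermitian form of [SS]. The pairing $S$ is $\mathcal D$-linear in the first variable and $\overline{\mathcal D}$-linear in the second. It is compatible with closed embeddings, smooth pullbacks and external products.

Let $g$ be a smooth function and $\beta\in(0,1]$. Put $\mathsf N=\partial_gg-\beta$ on $\mathrm{gr}_V^\beta$. The associated graded of the monodromy filtration has a Lefschetz decomposition $\bigoplus\mathsf N^jP_l$, with
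$$F_p=\bigoplus\mathsf N^jF_{p-j}P_l.$$
Up to a nonzero constant, $P_l$ is polarized by
$$\operatorname{Res}_{s=-\beta}\ (s+\beta)^l\,\big\langle S(m,\overline{m'}),|g|^{2s}\phi\big\rangle,\tag{2.1}$$
where $\phi$ is a test density and $m,m'\in V^\beta$ lift the given classes.

A polarization pairs each nonzero section of the lowest Hodge piece nontrivially with itself. This is the Hodge–Riemann relation at a general point of the support of the section.

Following [CM1], call a function *constructible* if it is a polynomial in globally subanalytic functions and logarithms of positive globally subanalytic functions. The main theorem of [CM1] says that absolutely convergent parameter integrals of constructible functions are constructible.

**Lemma 2.2.** *Let $\mathcal M$ be a polarized Hodge module on an affine space. On every ball, $S(m,\overline m)$ is a finite sum of derivatives of measures that have integrable constructible densities on subanalytic manifolds.*

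*Proof.* We may assume that $\mathcal M$ has strict support $\Sigma$. Choose a function $h$, nonzero on $\Sigma$, such that $\Sigma^\circ=\Sigma\setminus\{h=0\}$ is smooth and $\mathcal M$ comes from a variation of Hodge structure on it. Choose finitely many sections $m_i$, killed by the ideal of $\Sigma$, that generate $\mathcal M$ where $h\ne0$. By strict support, the sections $h^km_i$ generate $\mathcal M$ for every $k$.

Where $h\neq0$, the distribution $S(m_i,\overline{m_j})$ is a density on $\Sigma^\circ$. The connection is regular and has quasi-unipotent local monodromy. On a log resolution, the density is therefore locally a finite sum of terms
$$a(z)\overline{b(z)}\prod|z_i|^{2c_i}(\log|z_i|)^{k_i},$$
with $a,b$ meromorphic and $c_i\in\mathbf Q$. So it is constructible, and it becomes bounded after multiplication by a power of $|h|^2$. A further power kills any distribution supported on $\{h=0\}$ in the given ball. Hence $S(h^km_i,\overline{h^km_j})$ is a measure of the required kind for $k\gg0$. ∎

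## 3. Reduction to a hypersurface

Put $W=X\times(\mathbf A^r\setminus0)$, with coordinates $\xi$ on the second factor. Let $\mathcal N$ be the pullback of $\mathcal M$ to $W$. The function $g=\sum\xi_it_i$ is smooth on $W$. The following lemma adapts the comparisons in [Mus], [CDMO] and [CD, §7].

**Lemma 3.1.** *Let $\beta\in(0,1]$. A section $m$ lies in $V^\beta\mathcal M$ at $x$ if and only if it lies in $V_g^\beta\mathcal N$ at every point of $\{x\}\times(\mathbf A^r\setminus0)$.*

*Proof.* Let $\mathcal B=\mathcal M[\xi][\partial_z]\delta$ be the direct image of $\mathcal M[\xi]$ under the graph embedding $z=g$ of $X\times\mathbf A^r$. On $W$, the condition $m\in V^\beta_g\mathcal N$ is equivalent to $m\delta\in V^\beta\mathcal B$. Direct calculation gives
$$(t_i\partial_jm)\delta=(t_i\partial_j-\xi_j\partial_{\xi_i})(m\delta),\tag{3.1}$$
$$(\partial_zz-1)(t_im\delta)=-z\partial_{\xi_i}(m\delta),\tag{3.2}$$
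$$((\theta+r)m)\delta=\partial_zz(m\delta)+\textstyle\sum_i\partial_i(t_im\delta).\tag{3.3}$$

We first show that $(V^\beta\mathcal M)\delta\subseteq V^\beta\mathcal B$. By (3.1) and coherence over $V^0\mathcal D_X$, the left side lies in some $V^c\mathcal B$. Suppose $c<\beta$, and let $\pi:V^\beta\mathcal M\to\mathrm{gr}_V^c\mathcal B$ be the induced map. Since $c\ne1$, (3.2) shows that $\pi$ kills $\sum t_iV^\beta\mathcal M$. Then (3.3) gives $\pi\circ(\theta+r)=\partial_zz\circ\pi$.

There is a polynomial $b$ with roots $\ge\beta$ such that $b(\theta+r)V^\beta\mathcal M\subseteq\sum t_iV^\beta\mathcal M$. As $b(\partial_zz)$ is invertible on $\mathrm{gr}_V^c\mathcal B$, we get $\pi=0$. By discreteness, we may increase $c$ to $\beta$.

For the converse, give $m\xi^\gamma\partial_z^j\delta$ the degree $d=j-|\gamma|$. The operator $\sum\xi_i\partial_{\xi_i}+\partial_zz$ acts on it by $-d$, so $V^\beta\mathcal B$ is graded. Define $\varphi(m\xi^\gamma\partial_z^j\delta)=\partial^\gamma m$. On elements of degree $d$,
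$$\varphi\partial_i=0,\quad \varphi\xi_i=\partial_i\varphi,\quad \varphi\partial_{\xi_i}=-t_i\varphi,\quad \varphi\partial_z=\varphi,\quad \varphi z=(\theta+r-d)\varphi.$$

For $e$ of degree $d$, let $o(e)$ be the $V$-order of $\varphi(e)$ minus $d$. The operators $\xi_i$, $\partial_{\xi_i}$ and $\partial_zz$ do not decrease $o$, and $z$ increases it by at least one. For fixed $e$, the number $o(Re)$ is bounded below as $R$ ranges over $\mathcal D_{X/\mathbf A^r}$. Writing operators with the $\partial_i$ on the left, we conclude from coherence that $o$ is bounded below on homogeneous elements of $V^\beta\mathcal B$.

Let $c$ be its minimum. There is a polynomial $b$ with roots $\ge\beta$ such that $b(\partial_zz)V^\beta\mathcal B\subseteq zV^\beta\mathcal B$. If $c<\beta$, this contradicts the invertibility of $b(\theta+r-d)$ on $\mathrm{gr}_V^{c+d}\mathcal M$. Thus $c\ge\beta$.

Now suppose $m\delta\in V^\beta\mathcal B$ along $\{x\}\times(\mathbf A^r\setminus0)$. By homogeneity, after shrinking $X$ we have $\xi^\gamma m\delta\in V^\beta\mathcal B$ for all $|\gamma|\gg0$. Hence $\partial^\gamma m\in V^{\beta-|\gamma|}\mathcal M$, and (V2) gives $m\in V^\beta\mathcal M$. ∎

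## 4. The Hodge filtration of the twisted modules

Fix $\ell\in\mathbf Z$ and $\beta\in(0,1)\cap\mathbf Q$. The arguments of this section follow the restriction and semicontinuity theorems for Hodge ideals [MP]. See [DY] for the general relation between twists and $V$-filtrations.

Let $T$ be a smooth variety with a morphism $y:T\to\mathbf A^r$. On $W\times T$, put
$$g_T=\textstyle\sum\xi_i(t_i-y_i),\qquad \mathcal N_T=\mathcal N\boxtimes\mathcal O_T,\qquad \mathcal K_T=\mathcal N_T(*g_T)\,g_T^{-\beta}.$$
The function $g_T$ is smooth. The module $\mathcal K_T$ underlies a mixed Hodge module, namely the direct image from $\{g_T\neq0\}$ of the twist of $\mathcal N_T$ by a rank one unitary variation.

Define the coherent sheaf
$$\mathcal R_T=\Big(\bigoplus_{j\le\ell}F_j\mathcal N_T\cdot e_j\Big)\Big/\big\langle\, g_Tn\,e_j-n\,e_{j+1}\;:\; n\in F_j\mathcal N_T,\ j<\ell\,\big\rangle.$$
Its formation commutes with base change in $T$. Map it to $\mathcal K_T$ by $e_j\mapsto g_T^{\,j-\ell-\beta}$, and call the image $\mathcal P_T$. By (V4),
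$$F_\ell\mathcal K_T=\sum_{k\ge0}\partial_{g_T}^k\big(F_{\ell-k}V^\beta_{g_T}\mathcal N_T\cdot g_T^{-\beta}\big)\subseteq\mathcal P_T.\tag{4.1}$$
We say that $T$ is *full* at a point of $W\times T$ if $\mathcal R_T\to\mathcal K_T$ is injective with image $F_\ell\mathcal K_T$ there.

**Lemma 4.1.** *If $\alpha_x(\mathcal M)\ge\ell+\beta$, then $T=\{0\}$ is full along $\{x\}\times(\mathbf A^r\setminus0)$.*

*Proof.* Lemmas 2.1 and 3.1 give $F_\ell\mathcal N\subseteq V_g^\beta\mathcal N$. For $j\le\ell$ and $n\in F_{j-k}\mathcal N$, we claim that $ng^{-\beta-k}\in F_j\mathcal K$. The case $k=0$ follows from (V4). The general case follows by induction from
$$(\beta+k-1)\,ng^{-\beta-k}=(\partial_gn)g^{-\beta-k+1}-\partial_g(ng^{-\beta-k+1}).$$
Thus $\mathcal P=F_\ell\mathcal K$.

For injectivity, suppose that $\sum n_je_j$ maps to zero. Let $j$ be its smallest index. If $j<\ell$, then $n_j=gn$ with $n\in F_\ell\mathcal N\subseteq V^\beta_g\mathcal N$. The section $n$ lies in $F_j$ where $g\ne0$, so it lies in $F_j$ by (V4). A defining relation of $\mathcal R$ therefore removes the term of index $j$. We are finally left with a single term $n_\ell e_\ell$, and $n_\ell=0$ because $V_g^\beta\mathcal N$ has no $g$-torsion. ∎

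**Lemma 4.2.** *Let $H=\{\tau=0\}\subset T$ be a smooth hypersurface. If $H$ is full at a point, then so is $T$, and $\mathcal P_T\subseteq V_\tau^1\mathcal K_T$ at that point.*

*Proof.* The module $\mathcal K_T$ has no $\tau$-torsion, and $\mathcal K_T/\tau\mathcal K_T=\mathcal K_H$. The functor $i^!$ commutes with direct image from $\{g_T\ne0\}$, and on that open set the restriction is non-characteristic. So (V5) shows that
$$F_\ell V_\tau^1\mathcal K_T\longrightarrow F_\ell\mathcal K_H\tag{4.2}$$
is surjective.

By assumption, $\mathcal R_T/\tau\mathcal R_T=\mathcal R_H$ injects into $\mathcal K_H$. Hence the kernel $\mathcal E$ of $\mathcal R_T\to\mathcal K_T$ satisfies $\mathcal E=\tau\mathcal E$, and it vanishes at our point. It follows that $\mathcal P_T/\tau\mathcal P_T=F_\ell\mathcal K_H$. Now (4.1), (4.2) and Nakayama's lemma give $\mathcal P_T=F_\ell V^1_\tau\mathcal K_T$. ∎

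**Lemma 4.3.** *The set of $(w,y)\in W\times\mathbf A^r$ such that $\{y\}$ is full at $w$ is Zariski open.*

*Proof.* For any $T$, the fibers $W\times\{a\}$ are non-characteristic for $\mathcal K_T$ when $a$ lies in a dense open subset. By generic freeness, we may also assume that $\mathcal K_T/\mathcal P_T$, $\mathcal P_T/F_\ell\mathcal K_T$ and $\mathcal P_T$ are flat over this subset. For such $a$, the point $\{a\}$ is full at $w$ exactly when $T$ is full at $(w,a)$. Noetherian induction shows that our set is constructible.

Suppose that it is not open. Then some smooth pointed curve $(C,0)$ maps to $W\times\mathbf A^r$, with $0$ mapping into the set and the general point mapping outside it. Lemma 4.2 shows that $T=C$ is full near $(w(0),0)$. Hence $\{y(c)\}$ is full at $w(c)$ for general $c$, a contradiction. ∎

## 5. From arcs to uniform estimates

In this section, $W$ is any smooth variety and $\mathcal K$ is any polarized Hodge module on $W\times\mathbf A^r$. Fix $n\in F_\ell\mathcal K$ and put $\Theta=S(n,\overline n)$. A module defined on $\{\tau\neq0\}$ is always extended across $\tau=0$ by $j_*$.

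**Proposition 5.1.** *Let $\Omega\subset W$ and $\Omega'\subset\mathbf C^r$ be Euclidean open sets. Suppose that, for every polynomial map $y(\tau)$ with $y(0)\in\Omega'$ and every $\nu\ge1$, the pullback of $n$ under the smooth map*
$$W\times\mathbf A^r\times\mathbf G_m\to W\times\mathbf A^r,\qquad(w,v,\tau)\mapsto(w,\,y(\tau)+\tau^\nu v)$$
*lies in $V^1_\tau$ along $\Omega\times\mathbf A^r\times\{0\}$. Then $\int_W\Theta\chi\in\mathcal C^{-\eta}(\Omega')$ for every test density $\chi$ on $\Omega$ and every $\eta>0$.*

The statement is local on $W$ and compatible with closed embeddings, so we assume $W=\mathbf A^d$. We first bound the cost of rescaling $w$ as well. Choose $p_0\le\ell$ with $F_{p_0-1}\mathcal K=0$, and put $k=2(\ell-p_0+d+1)$.

**Lemma 5.2.** *Let $w(\tau),y(\tau)$ be polynomial maps with $w(0)\in\Omega$ and $y(0)\in\Omega'$, and let $\mu,\nu\ge0$ be integers. For every $\eta>0$,*
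$$\Theta\big(w(\tau)+\tau^\mu w',\ y(\tau)+\tau^\nu v\big)=O(|\tau|^{-k\mu-\eta})$$
*as a distribution in $(w',v)$. If $\mu=0$, we make no substitution in $w$ and keep $w\in\Omega$. If $\nu=0$, we make no substitution in $y$.*

*Proof.* After the substitution in $y$, the section $n$ lies in $V_\tau^1$. The substitution in $w$ is a composite of $\mu$ substitutions of the form $w=c+\tau w'$. We claim that each of them lowers the $V_\tau$-order by at most $k/2$.

Multiply $n$ by a power of $\tau$ so that the known lower bound for its order lies in $[0,1)$. By (V4), $n$ then lies in $F_\ell$ of the extended module. By (V3), it lies in $V^{p_0-\ell}$ along the subvariety $\{w=c,\ \tau=0\}$, which has codimension $d+1$. The substitution turns the Euler field of this subvariety into $\tau\partial_\tau$, and sends its $V^1\mathcal D$ into $V^1_\tau\mathcal D$. By (V1), the new order is at least $p_0-\ell-d$. This proves the claim.

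Thus $n\in V_\tau^a$ with $a=1-k\mu/2$. For sections $e,e'\in V_\tau^a$ and a test function $\psi(w',v)$, let $I_{e,e'}(\tau)$ be the fiberwise pairing of $S(e,\overline{e'})$ with $\psi$. We show that $I_{n,n}=O(|\tau|^{2a-2-\eta})$. Multiplying by a power of $\tau$, we may assume $a>0$.

Near $\tau=0$, the module $V^a$ is finitely generated over the differential operators relative to $\tau$. Indeed, $\mathrm{gr}^FV^a$ is coherent over $\mathrm{gr}^FV^0\mathcal D$ [Sai88, §3.4]. The symbol of $\tau\partial_\tau$ is nilpotent on it modulo $\tau$, because $F_pV^{a+1}=\tau F_pV^a$. Finite generation follows from Nakayama's lemma.

Since distributions have finite order locally, there is consequently a single $L_0$ such that every $I_{e,e'}$ is $O(|\tau|^{-L_0})$. For any $L$, some polynomial $b$ with roots $\ge a-1$ satisfies $b(\tau\partial_\tau)V^a\subseteq\tau^LV^a$. Therefore
$$b(\tau\partial_\tau)I_{n,n}\quad\text{and}\quad b(\bar\tau\partial_{\bar\tau})I_{n,n}$$
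are $O(|\tau|^{L-L_0})$, together with all their logarithmic derivatives.

The radial operator is $\tau\partial_\tau+\bar\tau\partial_{\bar\tau}$. Some polynomial in it, with roots $\ge2a-2$, therefore sends $I_{n,n}$ to $O(|\tau|^{L-L_0})$. Taking $L$ large and integrating this Euler equation gives the bound. ∎

*Proof of Proposition 5.1.* Fix balls $B\Subset\Omega$ and $B'\Subset\Omega'$ of radius at most one. Let $A$ be the order of $\Theta$ near $\overline B\times\overline{B'}$ plus $2d+2r$. Choose $Q\ge k+2A+3$ larger than the orders of the derivatives in Lemma 2.2.

Let $\kappa(w,y)=\kappa'(w)\kappa''(y)$, where both factors are semialgebraic $C^Q$ functions of integral one, supported in the unit balls. Put $\kappa_{\delta,\varepsilon}=\delta^{-2d}\varepsilon^{-2r}\kappa(w/\delta,y/\varepsilon)$. On the set where $B(w,3\delta)\subset B$ and $B(y,3\varepsilon)\subset B'$, define
$$\Phi(w,y,\delta,\varepsilon)=\delta^k\,(\Theta*\kappa_{\delta,\varepsilon})(w,y).$$
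This function is continuous. It is constructible by Lemma 2.2, and $|\Phi|\le C(\delta\varepsilon)^{-A}$. Put
$$c_0=\inf\{c\ge0:(\delta\varepsilon)^c\Phi\text{ is bounded}\}.$$
We will prove that $c_0=0$. Suppose instead that $c_0>0$.

**Step 1. The exponent $c_0$ is attained on an arc.** By subanalytic rectilinearization [CM2], finitely many charts $(0,1)^N$ cover a dense subset of the parameter set, with the following properties. The charts are analytic on the closed cube. In each chart, $\delta$, $\varepsilon$ and the nonzero subanalytic functions occurring in $\Phi$ are Laurent monomials times units. Thus
$$\Phi=\sum_\gamma(\log z)^\gamma U_\gamma(z),$$
a finite sum in which each $U_\gamma$ is analytic up to a monomial denominator.

Let $e_i$ be the order of $\delta\varepsilon$ along $z_i=0$, and let $o_i$ be the least order of the $U_\gamma$. If $e_i=0$, then $\Phi$ is bounded near a general point of this face. So every $U_\gamma$ has order $\ge0$ there, and order $\geq1$ when $\gamma_i>0$. It follows that $c_0$ is the maximum of $-o_i/e_i$ over all charts and all $i$ with $e_i>0$.

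Let $z_i=\sigma\to0$ for a maximizing index, with the other coordinates fixed and general. We obtain an analytic arc on which
$$\delta\asymp\sigma^\mu,\qquad\varepsilon\asymp\sigma^\nu,\qquad|\Phi|\gtrsim\sigma^{-ec_0},\qquad e=\mu+\nu>0.\tag{5.1}$$

**Step 2. A reproducing formula** (compare [Ryc]). For small $\rho>0$, put $\rho_j=2^{-j}\rho$ and
$$A_j=1-(1-\kappa_{\rho_j,\rho_j}*)^Q.$$
Each $A_j$ is convolution with $\kappa_{\rho_j,\rho_j}$, followed by convolution with a measure of bounded mass supported within distance $O(\rho_j)$ of the origin. For compactly supported $h\in C^Q$, we have $\|(1-A_j)h\|_\infty\le C\rho_j^Q\|h\|_{C^Q}$. Telescoping gives, with convergence in $C^Q$,
$$h=A_0h+\sum_{j\ge0}\big(A_{j+1}(1-A_j)h-A_j(1-A_{j+1})h\big).\tag{5.2}$$

**Step 3. A better bound on the arc.** Let $\phi_\rho$ be a smooth mollifier at scale $\rho$. Write $\kappa=\kappa^\flat+h$, where $h=(1-\phi_\rho*)^Q\kappa$. Then $\kappa^\flat$ is smooth, with $\|\kappa^\flat\|_{C^K}=O(\rho^{-K})$ for each $K$. The function $h$ has bounded $C^Q$-norm, and $\|h\|_\infty=O(\rho^Q)$.

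Apply Lemma 5.2 to the Taylor polynomials of $w(\sigma)$ and $y(\sigma)$, with $\eta=ec_0/2$. The coordinates in that lemma differ from our rescaled coordinates by affine maps that are bounded and have bounded inverses. By the Banach–Steinhaus theorem, there is a $K$ such that $\kappa^\flat$ contributes
$$O(\rho^{-K}\sigma^{-ec_0/2})$$
to $\Phi$ along the arc.

Expand $h$ by (5.2). For small $\rho$, all the centers and scales that occur remain in the parameter set. So for $c_0<c\le A+1$, the contribution of $h$ is at most
$$C\sum_j\rho_j^{\,Q-k-2c}\sigma^{-ec}=O(\rho\,\sigma^{-ec}).$$
Take $\rho=\sigma^\omega$, where $\omega>0$ and $K\omega<ec_0/2$. Then take $c$ with $e(c-c_0)<\omega$. Both contributions are $o(\sigma^{-ec_0})$, contradicting (5.1).

**Step 4. Conclusion.** We have shown that $|\Theta*\kappa_{\delta,\varepsilon}|\le C_\eta\delta^{-k-\eta}\varepsilon^{-\eta}$ for $0<\eta<1$. Let $\chi$ be supported in $B$, and let $\psi$ be a test function on the unit ball of $\mathbf C^r$. Apply (5.2) to $\chi$ with the kernel $\kappa'$, and to $\psi$ with the kernel $\kappa''$. The pairing of $\Theta$ with $\chi\cdot\varepsilon^{-2r}\psi((\cdot-y)/\varepsilon)$ is then bounded by
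$$C\|\psi\|_{C^Q}\,\varepsilon^{-\eta}\sum_{i,j\ge0}2^{-i(Q-k-\eta)}2^{-j(Q-\eta)},$$
locally uniformly in $y\in B'$. The series converges, and a partition of unity finishes the proof. ∎

## 6. Proof of Theorem A

### 6.1. Regularity

By the polarization identity, we may assume $m=m'$. Choose $\ell\geq p$ and $\beta\in(0,1)\cap\mathbf Q$ such that $\ell+\beta\le\alpha$ and $s<2(a-r)$, where $a=\ell+\beta-p>0$.

Take $T=\mathbf A^r$ in Section 4, and write $\mathcal K=\mathcal K_T$. Locally, $g_T$ can replace one of the coordinates $y_i$. In these coordinates, $\mathcal K$ is the external product of a smooth pullback of $\mathcal M$ with the rank one module generated by $g_T^{-\beta}$. It is therefore a polarized Hodge module. The section $n=mg_T^{-a}$ lies in $F_\ell\mathcal K$, and
$$S(n,\overline n)=S(m,\overline m)\,|\xi\cdot(t-y)|^{-2a},$$
where the last factor is defined by analytic continuation.

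By Lemmas 4.1 and 4.3 and compactness, there are neighborhoods $\Omega$ of $x$ and $\Omega'$ of $0$ such that every $y\in\Omega'$ is full on $\Omega\times\{1<|\xi|<2\}$. We may assume $t(\Omega)\subset\Omega'$.

Consider the morphism $\mathbf A^r\times\mathbf A^1\to\mathbf A^r$ given by $y(\tau)+\tau^\nu v$, where $\nu\ge1$ and $y(0)\in\Omega'$. It is constant on $\tau=0$, so that hypersurface is full at the points in question. By Lemma 4.2, the pullback of $n$ lies in $V^1_\tau$. This remains true after inverting $\tau$. Hence Proposition 5.1 applies.

Let $\varrho(\xi)\ge0$ be a nonzero radial test function on $\{1<|\xi|<2\}$. Integrating against $\chi\varrho$, we obtain
$$u_{m,m,\chi}*K\in\mathcal C^{-\eta}(\Omega'),\qquad K(t)=\int\varrho(\xi)\,|\xi\cdot t|^{-2a}\,d\xi,$$
for every $\eta>0$.

Since $a$ is positive and nonintegral, the Fourier transform of $|z|^{-2a}$ on $\mathbf C$ is a nonzero multiple of $|\zeta|^{2a-2}$. Thus $\widehat K$ is a nonzero multiple of a positive, radial, homogeneous measure, namely $|\zeta|^{2a-2r}$. Convolution with $K$ is therefore elliptic of order $2a-2r$. It follows that $u_{m,m,\chi}\in\mathcal C^{2a-2r-\eta}$ on $\Omega'$, which contains its support. This proves (a).

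### 6.2. Sharpness

Write $\alpha=q+\beta$ with $q\in\mathbf Z$ and $\beta\in(0,1]$. We prove a stronger form of (b), using the positivity of nearby cycles as in [DLY].

**Proposition 6.1.** *There are $m\in F_q\mathcal M$ and $\chi$, supported arbitrarily near $x$, for which $u=u_{m,m,\chi}$ has no decomposition*
$$u=u_0+u_1,\qquad u_0\text{ smooth},\qquad\varepsilon^{2(r-\beta)}u_1(\varepsilon t)\to0\ \text{ weakly on }\mathbf C^r\setminus0\ \text{ as }\varepsilon\to0.\tag{6.1}$$

*Proof.* We use $\mathcal N$ and $g$ from Section 3. By Lemmas 2.1 and 3.1, the invariant $\alpha$ of $\mathcal N$ along $g=0$ equals $q+\beta$ at some point $(x,\xi_0)$. We claim that at this point some primitive part $P_l$ of $\mathrm{gr}_V^\beta\mathcal N$ satisfies
$$F_{q-1}P_l=0\neq F_qP_l,\qquad\text{with }l\ge1\text{ if }\beta=1.$$

If $\beta<1$, then $F_q$ is the lowest Hodge piece of $\mathrm{gr}_V^\beta\mathcal N$. The claim follows from the Lefschetz decomposition.

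If $\beta=1$, then $F_{q+1}$ is the lowest Hodge piece of $\mathrm{gr}_V^0\mathcal N$. The strict support of $\mathcal N$ is not contained in $g=0$. Hence $F_{j+1}\mathrm{gr}_V^0=\partial_gF_j\mathrm{gr}_V^1$, and $g$ is injective on $\mathrm{gr}_V^0$. So $\mathsf NF_{q-1}\mathrm{gr}_V^1=0$ and $\mathsf NF_q\mathrm{gr}_V^1\ne0$. The claim again follows from the Lefschetz decomposition.

Lift a nonzero germ of $F_qP_l$ to $n\in F_qV^\beta\mathcal N$. By (2.1), some function $\langle S(n,\overline n),|g|^{2s}\phi\rangle$ has a pole of order at least $l+1$ at $s=-\beta$. After clearing denominators, $n$ is a polynomial in $\xi$ with coefficients in $F_q\mathcal M$. Products $\chi\cdot\varrho(\xi)$ span a dense space of test densities. Expanding $n$ and using the polarization identity, we find $m\in F_q\mathcal M$, $\chi$ and $\varrho$ such that
$$\zeta(s)=\langle u_{m,m,\chi},K_s\rangle,\qquad K_s(t)=\int\varrho(\xi)|\xi\cdot t|^{2s}d\xi,$$
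has such a pole. In particular,
$$(s+1)(s+\beta)\zeta(s)\not\to0\qquad\text{as }s\downarrow-\beta.\tag{6.2}$$

Suppose that (6.1) holds. We may take $u_0$ and $u_1$ compactly supported. Since $g$ is smooth, the contribution of $u_0$ has at most simple poles, at negative integers.

For $u_1$, use a dyadic partition of unity $\sum_j\psi(2^jt)=1$ on $\mathbf C^r\setminus0$. For $\operatorname{Re}s\gg0$, its contribution is
$$\sum_j2^{-2j(s+\beta)}c_j(s),\qquad c_j(s)=\big\langle2^{-2j(r-\beta)}u_1(2^{-j}t),\ \psi K_s\big\rangle.$$
The function $(s+1)K_s$ is holomorphic for $\operatorname{Re}s>-2$, with values in $C^\infty(\mathbf C^r\setminus0)$. By (6.1), $(s+1)c_j(s)\to0$ as $j\to\infty$, locally uniformly in $s$. The series therefore converges for $\operatorname{Re}s>-\beta$, and its product with $(s+1)(s+\beta)$ tends to zero as $s\downarrow-\beta$. This contradicts (6.2). ∎

Every $u\in\mathcal C^s$ with $s>2(\beta-r)$ has a decomposition (6.1). Take $u_0=0$ if $\beta<r$, and $u_0=u(0)$ if $\beta=r=1$. This proves Theorem A(b).

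## 7. Applications

*Proof of Theorem B.* Using étale coordinates on $Y$, we may assume $Y=\mathbf A^r$ and $f(x)=0$. Consider the polarized Hodge module
$$\mathcal B_f=\bigoplus_\gamma\mathcal O_X\partial^\gamma\delta_f,\qquad F_p\mathcal B_f=\bigoplus_{|\gamma|\le p}\mathcal O_X\partial^\gamma\delta_f,$$
on $X\times\mathbf A^r$. Up to a constant, $S(\delta_f,\overline{\delta_f})$ is the Dirac distribution along the graph. Thus the distributions attached to $F_0\mathcal B_f$ are the densities $f_*\chi$. Those attached to $F_q\mathcal B_f$ are sums of derivatives of such densities, of order at most $2q$.

Let $\ell\ge0$, $\beta\in(0,1]$ and $i=\min(\ell,r-1)$. By (V2) and the equality $F_{p+1}=F_p+\sum\partial_jF_p$ for $p\ge 0$,
$$F_\ell\mathcal B_f\subseteq V^\beta\mathcal B_f\iff F_{\ell-i}\mathcal B_f\subseteq V^{\beta+i}\mathcal B_f.$$
The right side is the condition defining $\widetilde\alpha_x(Z)\ge\ell+\beta$ in [CDMO]. Hence $\alpha_{(x,0)}(\mathcal B_f)=\widetilde\alpha_x(Z)$ by Lemma 2.1. The formula for $\widetilde\alpha_x(Z)$ now follows from Theorem A. Part (a) with $p=0$ gives one inequality. Any greater regularity would, after $2q$ differentiations, contradict part (b).

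By [CDMO] and [CDM], a local complete intersection of codimension $r$ is $k$-Du Bois if and only if $\widetilde\alpha\ge r+k$, and $k$-rational if and only if $\widetilde\alpha>r+k$. With a partition of unity, this proves (b) and the forward implication of (a).

Finally, suppose that every $f_*\chi$ is of class $C^{2k}$. Then $\widetilde\alpha_x(Z)\ge r+k$ at every point. If equality holds somewhere, then $q=r+k-1$ and $\beta=1$ in Proposition 6.1. Every distribution attached to $F_q\mathcal B_f$ is then a sum of derivatives, of order at most $2r-2$, of continuous functions. Subtracting the values of these functions at the origin gives a decomposition (6.1), a contradiction. ∎

*Proof of Corollary C.* Fix $y\in Y$, and let $\mathcal B_f$ be the module of the graph on $X\times Y$. The fiber over $y$ is proper and $k$-rational. So there is a $\beta>0$ with $F_{r+k}\mathcal B_f\subseteq V^\beta\mathcal B_f$ along $X\times\{y\}$.

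The direct images of $\mathcal B_f$ on $Y$ are polarizable Hodge modules [Sai88]. Their Hodge and $V$-filtrations are induced from the relative de Rham complex [BMS]. We index $F$ so that $F_p$ restricts to $F^{n-p}$ over the locus of smooth fibers. The terms of the subcomplex $F_{r+k}$ then involve only $F_j\mathcal B_f$ with $j\le r+k$. Hence $F_{r+k}\subseteq V^\beta$ holds for each direct image, and for its summand with strict support $Y$.

By Lemma 2.1, this summand has $\alpha_y>r+k$. Theorem A with $Z=\{y\}$ shows that its polarization on $F_p$ lies in $\mathcal C^s$ for some $s>2(k-p)$. ∎
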